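# Landau damping in the energy space for the unscreened Vlasov–Poisson system on $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Vlasov–Poisson system on $\mathbb R^3$ around the Maxwellian, with Coulomb or screened interaction, for bounded weak solutions of finite free energy. No regularity, spatial weight or neutrality is assumed. For data of any size, we prove that the electric field relaxes to the set of stationary fields. This holds as $t\to\infty$ for spherically symmetric solutions, and in time average for axisymmetric ones. For the Coulomb interaction around the Poisson equilibrium, the time-averaged result needs no symmetry. Below a positive threshold of the free energy the only stationary field is zero, and we obtain nonlinear Landau damping.

## 1. Introduction

Consider, for $(x,v)\in\mathbb R^3\times\mathbb R^3$ and $\alpha\ge0$,

$$\partial_tF+v\cdot\nabla_xF+E\cdot\nabla_vF=0,\qquad E=-\nabla\phi,\qquad(\alpha-\Delta)\phi=\rho:=\int(F-\mu)\,dv.\tag{1.1}$$

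The case $\alpha=0$ is the Coulomb interaction. The equilibrium $\mu(v)=\mu_0(|v|^2/2)$ has mass one. It is either the **Maxwellian** $(2\pi)^{-3/2}e^{-|v|^2/2}$, or a power law $c_\kappa\langle v\rangle^{-2\kappa}$ with $\kappa\ge2$, where $\langle v\rangle^2=1+|v|^2$. The case $\kappa=2$ is the **Poisson equilibrium**.

### Previous results

On the torus, Mouhot and Villani [14] proved Landau damping for small analytic and Gevrey perturbations. At low regularity it fails there, because of small BGK waves [13].

On $\mathbb R^3$ with screening, Bedrossian, Masmoudi and Mouhot [1] proved damping for small localized Sobolev data. The regularity was lowered in [7, 10]. Large quasi-neutral two-species data are treated in [21].

Without screening, long plasma waves are barely damped and the uniform Penrose condition fails. The linear theory is in [2, 6, 8, 16]. Nonlinear damping was proved by Ionescu, Pausader, Wang and Widmayer [12] for small, regular, localized perturbations of the Poisson equilibrium. See [15] for another proof, [11] for dimension two, and [17] for a relativistic Vlasov–Klein–Gordon model. To our knowledge, nonlinear damping for (1.1) with $\alpha=0$ near the Maxwellian was not known in any symmetry class, even for small analytic data.

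### Results

We use the classical energy–Casimir functional (see [9]), or *free energy*,

$$\mathcal H(F)=\iint\eta(F,v)\,dx\,dv+\frac12\int(|E|^2+\alpha\phi^2)\,dx,\qquad\eta(F,v)=\int_{\mu(v)}^F\Big(\frac{|v|^2}2-\mu_0^{-1}(y)\Big)dy\ge0.$$

For the Maxwellian, $\eta=F\log(F/\mu)-F+\mu$.

Fix $M\ge\max\mu$ and $H<\infty$. Let $\mathcal S$ be the set of distributional solutions of (1.1) on $[0,\infty)$ that are weak-$*$ continuous in time and satisfy

$$0\le F\le M,\qquad\phi(t)\in L^6,\qquad\mathcal H(F(t))\le H\quad\text{for all }t\ge0.$$

Every datum with these bounds has a solution in $\mathcal S$ with the same rotational symmetries (Lemma 5). Our theorems hold for every solution in $\mathcal S$ with the stated symmetry, so uniqueness is not needed. We treat three cases.

- **(a)** $F$ is spherically symmetric: $F(t,Ox,Ov)=F(t,x,v)$ for all rotations $O$. Here $\mu$ is any of the equilibria above and $\alpha\ge0$.
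- **(b)** $F$ is axisymmetric: the same identity holds for rotations about the $x_3$-axis. Again $\mu$ is any of the equilibria above and $\alpha\ge0$.
- **(c)** $F$ has no symmetry, $\mu$ is the Poisson equilibrium, and $\alpha=0$.

Let $\Sigma$ be the set of fields of time-independent elements of $\mathcal S$. Let $\Sigma_{\rm sph}$ be the set of fields of the spherically symmetric ones.

**Theorem 1 (relaxation for data of any size).** *Let $2<p<15/4$ and $F\in\mathcal S$.*

*In case (a),*
$$\operatorname{dist}_{L^p(\mathbb R^3)}(E(t),\Sigma_{\rm sph})\to0\quad\text{as }t\to\infty.$$
*For each $\varepsilon>0$, the total time during which this distance exceeds $\varepsilon$ is bounded independently of the solution.*

*In cases (b) and (c), for every $L>0$ and uniformly in the solution,*
$$\lim_{T\to\infty}\frac1T\int_0^Td_L(t)\,dt=0,\qquad d_L(t):=\sup_{x_0\in\mathbb R^3}\ \inf_{\bar E\in\Sigma}\|E(t)-\bar E\|_{L^p(B_L(x_0))}.$$

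Let $H_*\in[0,\infty]$ be the infimum of $\mathcal H$ over steady states with $0\le F\le M$ and $E\not\equiv0$.

**Theorem 2 (nonlinear Landau damping).** *One has $H_*>0$. Let $H<H_*$, $2<p<15/4$ and $F\in\mathcal S$.*

1. *In case (a), for every $R>0$,*
$$\|E(t)\|_{L^p}+\|\phi(t)\|_{L^\infty}+\|F(t)-\mu\|_{L^1(B_R\times\mathbb R^3)}\to0\quad\text{as }t\to\infty.$$
2. *In cases (b) and (c), $\frac1T\int_0^T(\|E(t)\|_{L^p}+\|\phi(t)\|_{L^\infty})\,dt\to0$.*
3. *In all three cases, $\frac1T\int_0^T\int_{|k|\ge k_0}|\hat E(t,k)|^2\,dk\,dt\to0$ for every $k_0>0$.*

Part 3 shows that the decay is not just spatial spreading: in time average, no electric energy remains at wave numbers bounded away from zero.

We do not treat the Maxwellian without symmetry. We also obtain no decay rates and no scattering profile for $F$, which [12] does provide for its class of data.

### Method

The proof uses very fast particles as probes.

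1. A time-dependent field changes the energy of a particle of large speed $U$ by about $U^{-1}$ times the X-ray transform of $\partial_t\phi$.
2. Most of these particles escape without losing that change.
3. The free energy bounds the phase-space volume of particles whose energy has changed.

So the field cannot remain time-dependent. Step 2 is the main difficulty, because a field that is merely bounded in $L^2$ could refocus the probes.

The use of high velocities comes from inverse scattering [5, 18]. Step 2 and the proof that $H_*>0$ use Serre's compensated integrability [20]. We compare trajectories through maximal functions, as in [3].

## 2. Preliminaries

Constants may depend on $\mu,\alpha,M,H$, but never on the solution. Constants written $C_M$ do not depend on $H$. We write $\mathcal M$ for the Hardy–Littlewood maximal operator. For $u\in W^{1,1}_{\rm loc}$ and $x,x'$ outside a null set,

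$$|u(x)-u(x')|\le C|x-x'|\big(\mathcal M|\nabla u|(x)+\mathcal M|\nabla u|(x')\big).\tag{2.1}$$

### 2.1. Bounds from the free energy

Put $f=F-\mu$. Then

$$\eta\ge c\min\{\langle v\rangle^6f^2,\ \langle v\rangle^2|f|\}.\tag{2.2}$$

For power laws this follows from $\eta=\frac12\langle v\rangle^2\mu\int_1^{F/\mu}(1-y^{-1/\kappa})\,dy$. For the Maxwellian, use $\eta\ge f^2/(2\max(F,\mu))$ when $F\le2\mu e^{|v|^2/4}$, and $\eta\ge\frac12f\log(F/\mu)$ otherwise.

Set $f_1=f\mathbf 1_{|f|\le\langle v\rangle^{-4}}$ and $f_2=f-f_1$. At every time,

$$\|f\|_2^2+\|\langle v\rangle^3f_1\|_2^2+\|\langle v\rangle^2f_2\|_1\le C_MH.\tag{2.3}$$

Hence $\int\langle v\rangle|f_1|\,dv$ is bounded in $L^2$. By the usual moment interpolation, $\int|f_2|\,dv$ is bounded in $L^1\cap L^{5/3}$ and $\int|v||f_2|\,dv$ is bounded in $L^1\cap L^{5/4}$. Calderón–Zygmund estimates give, summing over a tiling by unit cubes $Q$,

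$$\sum_Q\|E\|^2_{W^{1,5/3}(Q)}\le C_M(H+H^{6/5}).\tag{2.4}$$

So $E$ is bounded in $L^2\cap L^{15/4}$ and lies in a compact subset of $L^p_{\rm loc}$ for $p<15/4$. If $u$ is such a field or a difference of two, then $\sum_Q\|u\|^2_{L^p(Q)}\le C$. Together with $|\phi|\le C|x|^{-2}*|E|$, this gives

$$\|u\|_p^p\le C\sup_Q\|u\|_{L^p(Q)}^{p-2},\qquad\|\phi\|_\infty\le C(\|E\|_{5/2}+\|E\|_{7/2}).\tag{2.5}$$

Integrating (1.1) in $v$ gives $\partial_t\rho+\operatorname{div}j=0$ with $j=\int vf\,dv$. Therefore

$$\partial_tE=\nabla(\alpha-\Delta)^{-1}\operatorname{div}j\quad\text{is bounded in }L^2+L^{5/4},\tag{2.6}$$

and $\partial_t\phi$ is bounded in $L^6+L^{15/7}$. We use (2.6) to define $\partial_tE(t)$ for every $t$.

**Lemma 3.** *If $\hat\psi\in L^1\cap L^2$, then $t\mapsto\psi*\partial_tE(t)\in L^\infty$ is bounded and uniformly continuous, uniformly over $\mathcal S$.*

*Proof.* We have $\psi*\partial_tE=\tilde\psi*j$ for a matrix kernel $\tilde\psi\in L^2\cap C_0$. By (2.3), $j$ is bounded in $L^2+L^1$, and velocities $|v|\ge K$ contribute $O(K^{-1/2})$ in that norm. Up to a uniformly small error, $\psi*\partial_tE(t,x)$ is thus the pairing of $f(t)$ with an $x$-translate of a fixed function in $C_c^\infty(\mathbb R^6)$. Such pairings are uniformly Lipschitz in $t$ by (1.1). ∎

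Fix a radial $\chi\in C_c^\infty(B_1)$ with $\int\chi=1$. We measure the time dependence of the field by

$$\mathcal K=|x|^{-2}*\chi,\qquad\Lambda=\mathcal K*\partial_tE,\qquad D(t)=\|\Lambda(t)\|_\infty.$$

Lemma 3 applies to $\chi$, $\mathcal K$ and $\nabla\mathcal K$. So $\Lambda$ is bounded, uniformly continuous in $t$ and Lipschitz in $x$. It is also bounded in $L^6_x$, by the Hardy–Littlewood–Sobolev inequality. Sections 3–5 prove the following.

**Proposition 4.** *In case (a), for each $\delta>0$, the set $\{t:D(t)>\delta\}$ is covered by a bounded number of unit intervals. In cases (b) and (c), $\frac1T\int_0^TD\,dt\to0$. Both statements are uniform in the solution.*

### 2.2. Compactness and existence

**Lemma 5.** *(i) Every sequence in $\mathcal S$ has a subsequence $F_i$ and a limit $F\in\mathcal S$ such that, for every $t$, $F_i(t)\to F(t)$ weakly-$*$, and $E_i(t)\to E(t)$ weakly in $L^2$ and strongly in $L^p_{\rm loc}$ for $p<15/4$.*

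*(ii) If $0\le F_0\le M$ and $\mathcal H(F_0)\le H$, there is $F\in\mathcal S$ with $F(0)=F_0$ and with the rotational symmetries of $F_0$.*

*Proof.* (i) The equation gives weak-$*$ equicontinuity in time, so Arzelà–Ascoli applies. By (2.3) the velocity tails are uniformly small, so $\rho_i(t)\to\rho(t)$ in distributions. By (2.4) and uniqueness for the Poisson equation in $L^6$, the fields converge as stated. We can then pass to the limit in $E_iF_i$. The bound on $\mathcal H$ persists by convexity.

(ii) Replace the Poisson equation by $\phi=W_i*\rho$, where $\hat W_i=e^{-|k|^2/i}(\alpha+1/i+|k|^2)^{-1}$. Replace $f(0)$ by $f(0)\mathbf 1_{|x|+|v|\le R_i}$. Since $W_i$ is a Schwartz function, the usual iteration along characteristics gives a unique solution with $\langle v\rangle f\in L^1$. It is global, because $\frac d{dt}\|f\|_1\le\|E\|_1\|\nabla\mu\|_1\le C_i\|f\|_1$.

Along characteristics, $\frac d{dt}\eta=(E\cdot v)f$. Hence $\iint\eta+\frac12\int\rho\,W_i*\rho$ is conserved. Since $(\alpha+|k|^2)\hat W_i\le1$, this quantity dominates $\iint\eta+\frac12\int(|E|^2+\alpha\phi^2)$, and it is at most $H+1/i$ when $R_i$ is large. The bounds (2.3) and (2.4) are uniform in $i$, so the argument of (i) applies. Each step preserves rotational symmetries. ∎

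### 2.3. Compensated integrability

We use the following theorem of Serre [20]. If $A\in L^1(\mathbb R^N)$ takes values in positive semidefinite symmetric $N\times N$ matrices, and $\operatorname{Div}A$ is a finite measure, then

$$\int(\det A)^{1/(N-1)}\le C_N\|\operatorname{Div}A\|_{\rm TV}^{N/(N-1)}.\tag{2.7}$$

We combine it with an elementary bound. If $0\le h\le h_\infty$ on $\mathbb R^n$ and $\sigma=\int h$, then

$$\det\int w\otimes w\,h\,dw\ge c\,\sigma^{n+2}h_\infty^{-2}.\tag{2.8}$$

Indeed, a unimodular change of variables makes the matrix scalar, and $\int|w|^2h\ge c\,\sigma^{1+2/n}h_\infty^{-2/n}$.

**Lemma 6.** *Consider a measurable family of $W^{2,1}$ curves $\xi(s)\in\mathbb R^n$, indexed by a measure space of mass at most $m$. Each curve is defined on its own subinterval of a fixed bounded interval. Suppose that $|\xi'-w_0|\le u$ and $\int|\xi''|\,ds\le u$ for a fixed $w_0$. Suppose also that, at each $s$, the distribution of $(\xi(s),\xi'(s))$ has density at most $C_0$. Then the density $\sigma(s,\cdot)$ of $\xi(s)$ satisfies*

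$$\iint\sigma^{1+3/n}\,d\xi\,ds\le C(C_0)\,m^{1+1/n}u.$$

*Proof.* By a Galilean transformation, assume $w_0=0$. In the time variable $s'=us$, speeds and total accelerations are at most $1$, and the phase-space density $h$ is at most $C_0u^n$.

Let $A=\int(1,w)\otimes(1,w)\,h\,dw$ on $\mathbb R^{1+n}$. Integration by parts along each curve gives $\|\operatorname{Div}A\|_{\rm TV}\le Cm$. If $\bar w$ is the mean velocity, (2.8) gives

$$\det A=\sigma\det\int(w-\bar w)^{\otimes2}h\,dw\ge c\,\sigma^{n+3}u^{-2n}.$$

Apply (2.7) with $N=n+1$ and use $ds'=u\,ds$. ∎

## 3. Fast particles

### 3.1. Trajectories and the work done on them

Fix $T,U>0$. Choose $\theta\in C_c^\infty(\mathbb R^3)$ with $0\le\theta\le1$ and $\theta=1$ on $B_{4U}$. The vector field $b=(v+\phi\nabla\theta(v),\ \theta(v)E)$ is divergence free and lies in $L^\infty_tW^{1,1}_{\rm loc}$. Also $b/(1+|x|+|v|)\in L^\infty_t(L^1+L^\infty)$. By DiPerna–Lions [4], it has a measure-preserving flow on $[0,T]$, with the group property almost everywhere.

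The *measure of a set of trajectories* $(X,V)$ means its Lebesgue measure at any one time. As long as $|V|\le3U$, a trajectory solves $\dot X=V$, $\dot V=E(t,X)$. Moreover, given two times between which $|V|\le3U$, the function $F$ has the same value at both, for almost every such trajectory. To see this, mollify $F$ in $(x,v)$. The error in the equation tends to zero in $L^1_{\rm loc}$ by the commutator lemma of [4], and we integrate it along the measure-preserving flow.

**Lemma 7.** *Let $U\ge2$ and $0<\lambda<1$. Let $\mathcal A$ be the set of trajectories with $U/2\le|V|\le3U$ on $[0,T]$ and*

$$\big|\tfrac12|V(T)|^2-\tfrac12|V(0)|^2\big|\ge\lambda/U.$$

*Then $|\mathcal A|\le N(U,\lambda)$, a bound independent of $T$. For the Poisson equilibrium one can take $N(U,\lambda)=C\lambda^{-2}U^8$.*

*Proof.* On $\mathcal A$ we have $|\mu(V(T))-\mu(V(0))|\ge2\beta$, where $\beta=\lambda|\mu_0'(9U^2/2)|/(2U)$. Since $F$ is transported, $|f|\ge\beta$ at time $0$ or at time $T$. By (2.2), $|\mathcal A|\le C/\min(U^6\beta^2,U^2\beta)$. For the Poisson equilibrium, $\beta\approx\lambda U^{-7}$. ∎

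### 3.2. Clouds of probes

Let $\Omega=\{(y,w):|y|\le1,\ 1\le|w|\le2\}$, with normalized Lebesgue measure $\mathbb P$ and expectation $\mathbb E$. The *cloud launched at* $(t_0,x_0)$ consists of the trajectories, called *probes*, whose state at time $t_0$ is $(x_0+y,Uw)$ with $(y,w)\in\Omega$. An event of probability $\gamma$ is a set of trajectories of measure $\gamma|\Omega|U^3$.

We parametrize a probe by its *age* $s=U(t-t_0)$ and put $P=V/U$. Then

$$X'=P,\qquad P'=U^{-2}E(s),\qquad E(s):=E(t_0+s/U,X(s)),$$

as long as $|P|\le3$. Since the flow preserves measure, $(X(s),P(s))$ has density at most $1/|\Omega|$.

Let $U$ be large, $S_0=U^3$ and $t_0\in[U^2,T-U^2]$. For $0\le s\le S_0$, let $\Omega_s$ be the event

$$U^{-2}\int_0^s(1+s')|E(s')|\,ds'\le U^{-1/4}.$$

Define $\Omega_s$ symmetrically for $s<0$. Because $(X-sP)'=-sU^{-2}E$, on $\Omega_s$ we have

$$|P(s)-w|\le U^{-1/4},\qquad|X(s)-x_0-sP(s)|\le2.\tag{3.1}$$

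Given $X(s)$, this confines $P(s)$ to a ball of radius $C/\langle s\rangle$. So $X(s)$, restricted to $\Omega_s$, has density at most $C\langle s\rangle^{-3}$. Hence, for any function $g$,

$$\|\mathbf 1_{\Omega_s}g(X(s))\|_{L^q(\mathbb P)}\le C\langle s\rangle^{-3/q}\|g\|_q.\tag{3.2}$$

The same bound holds on all of $\Omega$ for the straight lines $x_0+y+sw$. Let $\mathcal G=\Omega_{S_0}\cap\Omega_{-S_0}$. Markov's inequality, applied to the integral up to the exit time, gives

$$\mathbb P(\mathcal G^c)\le CU^{1/4}U^{-2}\int_0^{S_0}\langle s\rangle^{-1/2}\,ds\le CU^{-1/4}.\tag{3.3}$$

On $\mathcal G$, the change of $|V|^2/2$ between the ages $-S_0$ and $S_0$ is $W_0=\int_{-S_0}^{S_0}E\cdot P\,ds$.

**Lemma 8.** *For every $\delta>0$ there are $\lambda\in(0,1)$ and $U_0$ with the following property. If $U\ge U_0$, $t_0\in[U^2,T-U^2]$ and $|\Lambda(t_0,x_0)|\ge\delta$, then*

$$\mathbb P\big(\mathcal G\cap\{|W_0|\ge2\lambda/U\}\big)\ge3\lambda.$$

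*Proof.* Define

$$\mathcal X(y,w)=\int_{-S_0}^{S_0}\partial_t\phi(t_0+s/U,\ x_0+y+sw)\,ds.$$

All limits below are as $U\to\infty$. They are uniform in $t_0$, $x_0$ and the solution.

*Step 1: $UW_0-\mathcal X\to0$ in probability.* The chain rule holds for $\phi$ along almost every probe of $\mathcal G$, by mollification and (3.2). It gives

$$UW_0=\int_{-S_0}^{S_0}\partial_t\phi(t_0+s/U,X(s))\,ds-U\big[\phi(t_0+s/U,X(s))\big]_{-S_0}^{S_0}.$$

By (3.2) with $q=6$, the last term has $L^1(\mathcal G)$ norm at most $CUS_0^{-1/2}=CU^{-1/2}$.

Let $a=\int_{-S_0}^{S_0}|E(s)|\,ds$. Then $\mathbb E[\mathbf 1_{\mathcal G}a]\le C$ and $|X(s)-x_0-y-sw|\le U^{-2}|s|a$. Put $g=\mathcal M|\partial_tE|$, which is bounded in $L^2+L^{5/4}$. By (2.1), the integral above differs from $\mathcal X$ by at most $Caa'$, where

$$a'=U^{-2}\int_{-S_0}^{S_0}|s|\big(g(X(s))+g(x_0+y+sw)\big)\,ds$$

and $g$ is evaluated at time $t_0+s/U$. By (3.2), $\mathbb E[\mathbf 1_{\mathcal G}a']\le CU^{-2}S_0^{1/2}=CU^{-1/2}$. Together with (3.3), this proves Step 1.

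*Step 2: $\mathcal X$ is not small.* Integrating by parts in $y$,

$$\int_\Omega\mathcal X\,\nabla\chi(y)\,dy\,dw=\int_{-S_0}^{S_0}\int_{1\le|w|\le2}(\chi*\partial_tE)(t_0+s/U,\ x_0+sw)\,dw\,ds.$$

The inner integral is $O(\langle s\rangle^{-3/2})$ by (2.6) and (3.2). By Lemma 3, we may therefore replace $t_0+s/U$ by $t_0$, and $S_0$ by $\infty$, with error $o(1)$. In polar coordinates the resulting integral equals $3\Lambda(t_0,x_0)$.

Let $y'$ be an independent copy of $y$, and put $Y=\mathcal X(y,w)-\mathcal X(y',w)$. Since $\int\nabla\chi=0$, we get $\mathbb E|Y|\ge c\delta$ for large $U$. On the other hand, Poincaré's inequality, (2.6) and (3.2) give

$$\|Y\|_{L^{5/4}}\le C\|\nabla_y\mathcal X\|_{L^{5/4}(\mathbb P)}\le C\int\langle s\rangle^{-3/2}\,ds\le C.$$

By Hölder's inequality, $|Y|\ge c\delta/2$ with probability at least $c'\delta^5$. Hence $\mathbb P(|\mathcal X|\ge c\delta/4)\ge c'\delta^5/2$. Step 1 and (3.3) finish the proof. ∎

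## 4. Escape of the probes under symmetry

We treat both symmetries together.

- In case (a), put $n=1$, $x^\perp=x$ and $\pi(x)=|x|$.
- In case (b), put $n=2$, $x^\perp=(x_1,x_2,0)$ and $\pi(x)=(|x^\perp|,x_3)$.

In both cases $\phi$ and $|E|$ depend only on $t$ and $\pi(x)\in\mathbb R^n$.

Fix $\delta>0$ and take $\lambda$ from Lemma 8. The function $|\Lambda(t)|$ is symmetric, uniformly Lipschitz and bounded in $L^6$. So there is $R=R(\delta)$ such that $|\Lambda(t,x_0)|\ge\delta$ implies $|x_0^\perp|\le R$. Choose $\nu\in(0,1/2)$ with $\mathbb P(|w^\perp|<2\nu)\le\lambda$, and put $\ell=2(R+2)/\nu$. In this section constants may depend on $\delta$, and $U$ is large depending on $\delta$.

Consider finitely many clouds whose centers satisfy $|x_0^\perp|\le R$. Their launch times lie in $[U^2,T-U^2]$ and are at least $\ell/U$ apart. In each cloud we keep only the probes of $\mathcal G$ with $|w^\perp|\ge2\nu$, and expectations are restricted to these probes. We describe positive ages. Negative ages are treated identically.

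Stop a probe at the first age $\tau$ at which $\int_{S_0}^\tau|E|\,ds=U^{-1}$. If there is no such age, let $\tau$ be its age at time $T$. Put $u=U^{-3}$, $P_*=P(S_0)$, $r=|X^\perp|$ and $\xi=\pi(X)$. We record four facts.

**(F1) Disjointness.** For $s\le\tau$ we have $|P-w|\le2U^{-1/4}$. So $r(s)\ge\nu s>R+1$ for $\ell\le s\le\tau$. An unstopped probe therefore cannot belong to a later cloud. Consequently, at any time, the unstopped probes of all the clouds together have density at most $1/|\Omega|$ in $(X,P)$.

**(F2) Reduced density.** The angular momentum $J=|X^\perp\times P^\perp|$ is conserved and is at most $2(R+1)$. So the $3-n$ tangential components of $P$ are $O(1/r)$. This cancels the Jacobian $r^{3-n}$ of polar coordinates. By (F1), the total density of $(\xi,\xi')$ is at most $C$.

**(F3) Straightness.** For $S_0\le s\le\tau$ we have $|P-P_*|\le u$, and $|X-x_0-sP_*|\le3su$ by (3.1). Also $r'>0$, $|P^\perp|^2=r'^2+J^2/r^2$, and $|\xi''|\le U^{-2}|E|+J^2/r^3$. Therefore

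$$|\xi'-\pi(P_*)|\le Cu,\qquad\int_{S_0}^\tau|\xi''|\,ds\le Cu,\qquad|\xi-\pi(x_0-x_0^\perp)-s\pi(P_*)|\le Csu.$$

**(F4) Spread of velocities.** Given $P_*$, (3.1) confines $X(S_0)$ to a ball of radius $2$. So in each cloud, $\pi(P_*)$ lies in any given cube of side $u$ with probability at most $Cu^n$.

**Lemma 9.** *Let $S\ge S_0$. Take $m$ of the clouds, launched within a time interval of length $S/U$. Let $\mathcal W_S$ be the sum over these clouds of $\mathbb E\int_S^{2S}\mathbf 1_{s\le\tau}|E(s)|\,ds$. Then*

$$\mathcal W_S\le CS^{\frac n3-\frac12}m^{\frac23}.\tag{4.1}$$

*If the clouds have the same center and are launched within a time interval of length $uS/U$, then*

$$\mathcal W_S\le CS^{\frac n3-\frac12}m^{\frac23}u^{\frac n3}.\tag{4.2}$$

*Proof.* Use the common clock $\bar s=Ut$. Let $\sigma(\bar s,\xi)$ be the total density of the unstopped probes with age in $[S,2S]$. Then $\mathcal W_S=\iint|E|\sigma\,d\xi\,d\bar s$ and $\iint\sigma\le mS$.

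On the support of $\sigma$, we have $r\ge\nu S$, and $\bar s$ ranges over an interval of length $2S$. Since $E$ is bounded in $L^2(\mathbb R^3)$, the integral of $|E|^2\,d\xi\,d\bar s$ over this region is at most $CS^{n-2}$. Hölder's inequality gives

$$\mathcal W_S^2\le CS^{n-2}\iint\sigma^2\le CS^{n-2}(mS)^{1-\frac n3}\Big(\iint\sigma^{1+\frac3n}\Big)^{\frac n3}.\tag{4.3}$$

Speeds and total accelerations are bounded, so (F2) and Lemma 6 bound the last integral by $Cm^{1+1/n}$. This proves (4.1).

For (4.2), sort the probes according to the cube of a grid of side $u$ that contains $\pi(P_*)$. There are $O(u^{-n})$ classes, each of mass at most $Cmu^n$ by (F4). At a given $\bar s$ the ages differ by at most $uS$. So, by the last bound in (F3), the position $\xi$ determines $\pi(P_*)$ up to $O(u)$. The densities of the classes therefore have boundedly overlapping supports. Applying Lemma 6 to each class, using (F3), gives

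$$\iint\sigma^{1+3/n}\le Cu^{-n}(mu^n)^{1+1/n}u=Cm^{1+1/n}u^2.$$

Insert this in (4.3). ∎

Call a probe *lost* if $\int_{S_0}^\tau|E|\,ds\ge\lambda/(6U)$, or if the analogous inequality holds for negative ages. A probe that is not lost is never stopped on $[0,T]$, and the work done on it at ages $|s|\ge S_0$ is at most $\lambda/U$. If also $|W_0|\ge2\lambda/U$, it belongs to the set $\mathcal A$ of Lemma 7. By (F1), different clouds contribute disjoint subsets of $\mathcal A$.

Suppose that we launch $m_{\rm tot}$ clouds, all at points where $|\Lambda|\ge\delta$. Lemmas 7 and 8 and the choice of $\nu$ give

$$2\lambda\,m_{\rm tot}-\sum_{\rm clouds}\mathbb P(\text{lost})\le\frac{N(U,\lambda)}{|\Omega|U^3}.\tag{4.4}$$

**Proof of Proposition 4 in case (a).** Sum (4.2), with $n=m=1$, over $S=2^iS_0$. For each cloud,

$$\mathbb E\int_{S_0}^\tau|E|\,ds\le CS_0^{-1/6}u^{1/3}=CU^{-3/2}.$$

So $\mathbb P(\text{lost})\le CU^{-1/2}$. Fix $U$ so large that this is at most $\lambda$. Then (4.4) bounds $m_{\rm tot}$ independently of $T$. Thus every $(\ell/U)$-separated subset of $\{t\ge U^2:D(t)>\delta\}$ has bounded cardinality, which proves the claim. ∎

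For $n=2$, the bound (4.2) for a single cloud is not summable in $S$. We use instead that the bounds of Lemma 9 are sublinear in $m$.

**Proof of Proposition 4 in case (b).** By Lemma 3 there is $t_\delta\in(0,1]$ such that $\|\Lambda(t)-\Lambda(t')\|_\infty\le\delta$ whenever $|t-t'|\le t_\delta$. Divide $[U^2,T-U^2]$ into intervals of length $t_\delta$, discarding the remainder. Let $K$ be the number of these intervals on which $D>2\delta$ somewhere.

For each such interval, choose $x_0$ with $|\Lambda(t,x_0)|\ge\delta$ throughout it. From $x_0$ launch $m=\lfloor t_\delta U/\ell\rfloor$ clouds, spaced $\ell/U$ apart and starting at the left endpoint. Then $K\le CT$ and $cU\le m\le U$.

We bound the sum of $\mathbb E\int_{S_0}^\tau|E|\,ds$ over all $Km$ clouds. Split the dyadic ages $S=2^iS_0\le UT$ into three ranges.

- For $S<U^4$, apply (4.2) to each cloud. The total is at most $CKm\,U^{2/3}U^{-2}\le CTU^{-1/3}$.
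- For $U^4\le S\le U^7$, we have $uS/U\ge1$. Apply (4.2) to each of the $K$ groups. The total is at most $CK\,U^{7/6}U^{2/3}U^{-2}\le CTU^{-1/6}$.
- For $S>U^7$, cover $[0,T]$ by at most $2UT/S$ intervals of length $S/U$. Each contains at most $S$ launches. By (4.1), the total is at most $C\sum_S(UT/S)S^{5/6}\le CTU^{-1/6}$.

By Markov's inequality, $\sum\mathbb P(\text{lost})\le CTU^{5/6}$. Now (4.4) gives

$$\frac KT\le CU^{-1/6}+\frac{CN(U,\lambda)}{U^4T}.$$

Let $T\to\infty$ and then $U\to\infty$. The set $\{D>2\delta\}$ has density zero, uniformly in the solution. Since $D$ is bounded and $\delta$ is arbitrary, the claim follows. ∎

## 5. Escape without symmetry for the Poisson equilibrium

### 5.1. The density equation

The next two formulas hold for all our $\mu$ and $\alpha$. By Hölder's inequality,

$$\int\|Ef(\cdot,v)\|_{L^{9/8}_x}\,dv\le C\,e(t),\qquad e(t):=\|E(t)\|_{18/7}+\|E(t)\|_{18/5}\le C.\tag{5.1}$$

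Here we used $\int\|f_1\|_{L^2_x}\,dv\le C$ and $\int\|f_2\|_{L^{18/11}_x}\,dv\le C\int\|f_2\|_{L^1_x}^{11/18}\,dv\le C$. The last bound follows from (2.3), since $\langle v\rangle^{-22/7}$ is integrable.

Move any given time to $0$. Duhamel's formula for free transport gives

$$\hat\rho(t,k)+\frac{|k|^2}{\alpha+|k|^2}\int_0^t(t-t')\,\hat\mu((t-t')k)\,\hat\rho(t',k)\,dt'=\hat\varrho(t,k),\tag{5.2}$$

where $\hat\mu(k)=\int e^{-ik\cdot v}\mu\,dv$ and

$$\varrho(t,x)=\int f(0,x-tv,v)\,dv-\operatorname{div}_x\int_0^t(t-t')\int(Ef)(t',x-(t-t')v,v)\,dv\,dt'.$$

For the rest of this section we are in case (c). Then $\hat\mu(k)=e^{-|k|}$ and, as in [12], equation (5.2) has the solution

$$\rho(t)=\varrho(t)-\int_0^t\sin(t-t')\,e^{-(t-t')|\nabla|}\varrho(t')\,dt'.\tag{5.3}$$

**Lemma 10.** *There is $g\ge0$, bounded in $L^\infty_tL^2_x$, such that outside a null set*

$$|E(t,x)-E(t,x')|\le\big(g(t,x)+g(t,x')\big)\big(1+|x-x'|\big).$$

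*On every time interval $I$ of length $T_1\ge1$ we have $g\le g_a+g_b$, with $\|g_a\|_{L^2(I\times\mathbb R^3)}\le C$ and $\|g_b(t)\|_{9/8}\le CT_1^3$.*

*Proof.* Put $E^\flat=(1-\Delta)^{-1}E$ and $g=C\mathcal M|\nabla E^\flat|+|E-E^\flat|$. The first assertion follows from (2.1).

Both $\nabla E^\flat$ and $E-E^\flat$ are images of $\langle\nabla\rangle^{-1}\rho$ under operators bounded on $L^2$ and on $L^{9/8}$. So it suffices to split $\langle\nabla\rangle^{-1}\rho$ with the stated bounds. Take $I=[0,T_1]$. Let $\varrho_a=\int f_1(0,x-tv,v)\,dv$ and $\varrho_b=\varrho-\varrho_a$, and let $\rho_a,\rho_b$ be their images under (5.3).

By (5.1) and the moment bounds for $f_2$, we have $\|\langle\nabla\rangle^{-1}\varrho_b\|_{9/8}\le CT_1^2$. Since $e^{-t|\nabla|}$ is a contraction on $L^{9/8}$, it follows that $\|\langle\nabla\rangle^{-1}\rho_b\|_{9/8}\le CT_1^3$.

It remains to bound $\rho_a$ in $L^2_{t,x}$. Let $\gamma(k)=\|\langle v\rangle^3\hat f_1(0,k,\cdot)\|_{L^2_v}$, which is bounded in $L^2_k$. Write $\hat\varrho_a=\int e^{-it|k|z}\beta_k(z)\,dz$, where $\beta_k(z)$ is the integral of $\hat f_1(0,k,\cdot)$ over the plane $v\cdot k=z|k|$. By Cauchy–Schwarz, $\|\langle z\rangle^2\beta_k\|_2\le C\gamma(k)$. With $\partial=\partial_t+|k|$, this bound and Plancherel's theorem give

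$$\|\hat\varrho_a\|_{L^2_t}\le C|k|^{-1/2}\gamma,\qquad\|\partial^2\hat\varrho_a\|_{L^2_t}\le C|k|^{3/2}\gamma,\qquad|\partial\hat\varrho_a(0)|\le C|k|\gamma.$$

For $|k|\ge1$, (5.3) gives $\|\hat\rho_a\|_{L^2_t}\le C\gamma$. For $|k|\le1$, integrate by parts twice in (5.3):

$$\hat\rho_a=e^{-t|k|}\big(\hat\varrho_a(0)\cos t+\partial\hat\varrho_a(0)\sin t\big)+\int_0^t\sin(t-t')\,e^{-(t-t')|k|}\,\partial^2\hat\varrho_a(t')\,dt'.$$

Thus $\|\hat\rho_a\|^2_{L^2_t}\le C|k|^{-1}|\hat\varrho_a(0)|^2+C\gamma^2$. Finally, $|\hat\varrho_a(0)|\le|k||\hat E(0)|+\|f_2(0)\|_1$, so the integral over $|k|\le1$ is bounded. ∎

### 5.2. Proof of Proposition 4 in case (c)

Fix $\delta$ and take $\lambda$ from Lemma 8. Given a large $T$, define $U$ by $T=U^{33/8}$, and put $T_1=U^{5/4}$. Apply Lemma 10 on consecutive intervals of length $T_1$, and set $g_a=0$ outside $[0,T]$. Then $\int\|g_a(t)\|_2\,dt\le CT\,T_1^{-1/2}$.

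Call a probe *alive at age* $s\ge0$ if, along it,

$$U^{-2}\int_0^s\big((1+s')g+|E|\big)\,ds'\le\tfrac1{100}.$$

Use the symmetric definition for $s<0$. Living probes have $|P-w|\le1/100$.

Suppose that two probes of one cloud are alive and have the same position at age $s>0$. Their difference $\zeta$ satisfies $|\zeta(0)|\le2$ and $\zeta(s)=0$. By Lemma 10,

$$\int_0^ss'|\zeta''|\,ds'\le\tfrac1{50}\big(1+\sup|\zeta|\big).$$

The Dirichlet Green function of $[0,s]$ with source at $s'$ is at most $s'$, so $\sup|\zeta|\le3$. The identity $s\zeta'(s)=-\zeta(0)+\int_0^ss'\zeta''\,ds'$ then gives $|\zeta'(s)|\le3/s$. As in Section 3.2, it follows that $X(s)$, restricted to living probes, has density at most $C\langle s\rangle^{-3}$. Hence (3.2) holds for living probes at all ages.

Apply (3.2) to $g$ for $|s|\le S_0$, and to $g_a$ and $g_b$ for $|s|\ge S_0$. The probability that a probe dies during $[0,T]$ is at most

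$$C\big(U^{-1/2}+U^{-2}T_1^3S_0^{-2/3}+B(t_0)\big),\qquad B(t_0)=U^{-2}\int_{|s|\le UT}|s|^{-1/2}\|g_a(t_0+s/U)\|_2\,ds.$$

The second term equals $U^{-1/4}$. For the third,

$$\int_0^TB\,dt_0\le CU^{-2}(UT)^{1/2}\,T\,T_1^{-1/2}=CTU^{-1/16}.$$

So $B\le U^{-1/32}$ outside a set of times of measure $CTU^{-1/32}$. Moreover, on probes that never die, $\int_{|s|\ge S_0}|E|\,ds$ has expectation at most $CS_0^{-1/2}=CU^{-3/2}$.

Let $\mathcal T$ be the set of $t_0\in[U^2,T-U^2]$ with $B(t_0)\le U^{-1/32}$ and $D(t_0)>\delta$. Let $t_1<\dots<t_m$ be a maximal $(\ell/U)$-separated subset of $\mathcal T$, with $\ell\ge1$ chosen below. Pick $x_i$ with $|\Lambda(t_i,x_i)|\ge\delta$.

By Lemma 8 and the bounds just proved, for large $U$ the cloud at $(t_i,x_i)$ contains a set $\mathcal B_i\subset\mathcal A$ of probes that never die, with $|\mathcal B_i|\ge2\lambda|\Omega|U^3$. A trajectory of $\mathcal B_{i'}$ is in $B_1(x_{i'})$ at time $t_{i'}$. The density bound therefore gives

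$$|\mathcal B_i\cap\mathcal B_{i'}|\le CU^3(\ell|i-i'|)^{-3}.$$

Choose $\ell=\ell(\delta)$ so that the sum over $i'\ne i$ is at most $\lambda|\Omega|U^3$. By Lemma 7,

$$m\lambda|\Omega|U^3\le|\mathcal A|\le C\lambda^{-2}U^8.$$

Hence $|\mathcal T|\le2\ell m/U\le C_\delta U^4=o(T)$. So $|\{t\le T:D(t)>\delta\}|=o(T)$, uniformly in the solution. This completes the proof of Proposition 4. ∎

## 6. Proof of Theorem 1

**Claim.** For every $\varepsilon,L>0$ there is $T_\varepsilon$ with the following property. If $F\in\mathcal S$ and $\int_t^{t+T_\varepsilon}D\le1/T_\varepsilon$, then $d_L(t)\le\varepsilon$. If $F$ is also spherically symmetric, then $\operatorname{dist}_{L^p}(E(t),\Sigma_{\rm sph})\le\varepsilon$.

Suppose not. Translate in time and, for the first assertion, in space. We obtain $F_i\in\mathcal S$ with $\int_0^iD_i\le1/i$ for which the conclusion fails at $t=0$ and $x_0=0$. Let $F$ be a limit given by Lemma 5.

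We have $\mathcal K\in L^2$ and $\mathcal K*(E_i(t)-E_i(0))=\int_0^t\Lambda_i\to0$. Hence $\mathcal K*(E(t)-E(0))=0$. Since $\hat{\mathcal K}=c|k|^{-1}\hat\chi$ is nonzero almost everywhere, $E$ does not depend on time. Neither do $\phi$ and $\rho$.

Let $\bar F$ be a weak-$*$ limit point of $\frac1T\int_0^TF\,dt$ as $T\to\infty$. It solves the stationary Vlasov equation with field $E$. It has density perturbation $\rho$, by the tail bounds in (2.3), and $\mathcal H(\bar F)\le H$ by convexity. So $E(0)\in\Sigma$, while $E_i(0)\to E(0)$ in $L^p(B_L)$. This is a contradiction.

In the spherical case, $E(0)\in\Sigma_{\rm sph}$. A distant unit cube $Q$ has many disjoint rotated copies, so $\|E_i(0)-E(0)\|_{L^p(Q)}$ is uniformly small for distant $Q$. By (2.5) the convergence holds in $L^p(\mathbb R^3)$, again a contradiction. This proves the claim.

In case (a), every time at which the distance exceeds $\varepsilon$ lies within $T_\varepsilon$ of the set $\{D>T_\varepsilon^{-2}\}$. By Proposition 4, such times form a bounded set whose measure is bounded independently of the solution.

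In cases (b) and (c),

$$|\{t\le T:d_L(t)>\varepsilon\}|\le T_\varepsilon^2\int_0^{T+T_\varepsilon}D\,dt=o(T).$$

Since $0\in\Sigma$, the function $d_L$ is bounded, and the theorem follows. ∎

## 7. Proof of Theorem 2

### 7.1. Steady states of small free energy have no field

Let $F$ be a steady state with $0\le F\le M$ and $\mathcal H(F)\le H\le1$. No symmetry is assumed, and in this subsection constants are independent of $H$. By (2.4) and (2.5), $\|\phi\|_\infty\le C\sqrt H\le1/4$ for small $H$.

We first show that $\|\phi\|_2\le C\sqrt H$. Take a nonzero radial $\vartheta\ge0$ in $C_c^\infty(\mathbb R^3)$, and integrate the equation against $v\vartheta(v)$. This gives

$$c_0E=\operatorname{div}\int v\otimes v\,\vartheta f\,dv-\int f\,(E\cdot\nabla_v)(v\vartheta)\,dv,\qquad c_0=-\frac13\int|v|^2\vartheta\,\mu_0'(|v|^2/2)\,dv>0.$$

The first integral is $O(\sqrt H)$ in $L^2_x$, and the second is $O(H)$ in $L^1_x$. Since $|\hat\phi|=|\hat E|/|k|$ and $|k|^{-1}\in L^2(B_1)$, we obtain the bound for $|k|\le1$. For $|k|\ge1$ it follows from $\|E\|_2^2\le2H$.

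Now put $G=F-\mu_0(|v|^2/2+\phi)$. It solves the stationary transport equation, with $\|G\|_\infty\le C$ and $\|G\|_2^2\le CH$. By renormalization [4] and a bounded pointwise limit, $h_z=\mathbf 1_{|G|>z}$ is also a stationary solution for every $z>0$. Its mass satisfies $m_z\le CH/z^2$. For large $|v|$ we have $h_z\le2|f_2|/z$, so $\iint|v|^2h_z<\infty$.

Let $\sigma_z=\int h_z\,dv$ and $A_z=\int v\otimes v\,h_z\,dv$. Then $A_z\in L^1$ and $\sigma_z\in L^1\cap L^{5/3}$. Also $\operatorname{Div}A_z=E\sigma_z$, which is in $L^1$ because $E\in L^{5/2}$. By (2.7) and (2.8),

$$\int\sigma_z^{5/2}\le C\|E\sigma_z\|_1^{3/2}<\infty.$$

Therefore

$$\|\sigma_z\|_2^2\le m_z^{1/3}\Big(\int\sigma_z^{5/2}\Big)^{2/3}\le Cm_z^{1/3}\|E\|_2\|\sigma_z\|_2.$$

Divide by $\|\sigma_z\|_2$ and integrate over $0<z<\|G\|_\infty$. Since $z^{-2/3}$ is integrable at $0$,

$$\Big\|\int|G|\,dv\Big\|_2\le CH^{1/3}\|E\|_2.$$

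Let $n_0(\phi)=\int\mu_0(|v|^2/2+\phi)\,dv$. For $|\phi|\le1/4$ we have $\phi\,(1-n_0(\phi))\ge c\phi^2$. The Poisson equation reads $(\alpha-\Delta)\phi+1-n_0(\phi)=\int G\,dv$. Multiplying by $\phi$ and integrating gives

$$\|E\|_2^2+c\|\phi\|_2^2\le CH^{1/3}\|\phi\|_2\|E\|_2.$$

For small $H$ this forces $\phi=0$. Thus $H_*>0$.

### 7.2. Decay of the field

Let $H<H_*$. Then $\Sigma=\{0\}$. Theorem 1 and (2.5) give the assertions about $E$ and $\phi$ in parts 1 and 2.

### 7.3. Local convergence of $F$ in case (a)

Fix any $U>0$ and $x_0$. Consider the cloud launched at $(t_0,x_0)$ on the time interval $[t_0,T]$. Stop a probe at the age $\tau$ where $\int_0^\tau|E|\,ds=U^2/10$, or at time $T$. Until then $|P-w|\le1/10$, and $|X|\ge s/2$ for $s\ge S_1:=3(|x_0|+1)$.

The proof of (4.1), with $n=m=1$, uses only these bounds and conservation of angular momentum. It applies to ages larger than $S_1$. For smaller ages we use that $X(s)$ has bounded density. For every $S\ge S_1$ we obtain

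$$\mathbb E\int_0^\tau|E|\,ds\le CS\sup_{t\ge t_0}\|E(t)\|_3+CS^{-1/6}.$$

So the left side tends to zero as $t_0\to\infty$, uniformly in $T$. With probability $1-o(1)$, a probe therefore reaches time $T$ unstopped, and its velocity and its value of $f$ change by $o(1)$.

Suppose that $\mathbb P(|f(t_i)|>\varepsilon)\ge\varepsilon$ for clouds launched at times $t_i\to\infty$, which we may take more than $S_1/U$ apart. Unstopped probes do not return to $B_1(x_0)$ after age $S_1$. So for large $i$ and $T>t_i$ we obtain disjoint sets of trajectories, each of measure at least $\varepsilon|\Omega|U^3/2$, on which $|f(T)|\ge\varepsilon/2$. For large $T$ this contradicts $\|f(T)\|_2\le C$.

Thus $f(t)\to0$ in measure on $B_1(x_0)\times\{U\le|v|\le2U\}$, for all $x_0$ and $U$. Since $f$ is bounded and has uniformly small velocity tails, $f(t)\to0$ in $L^1(B_R\times\mathbb R^3)$.

### 7.4. Decay of the electric energy

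Since $\rho$ is bounded in $L^2+L^{3/2}\subset H^{-1/2}$, frequencies $|k|\ge k_1$ contribute $O(1/k_1)$ to $\|E\|_2^2$. It therefore suffices to treat an annulus $\mathcal C=\{k_0\le|k|\le k_1\}$.

The one-dimensional marginals of $\mu$ are even and strictly decreasing on $(0,\infty)$. By Penrose's criterion [19] (see also [14]), the Laplace symbol of (5.2) has no zero in the closed right half-plane when $k\ne0$. The symbol is continuous and tends to $1$ at infinity, uniformly for $k\in\mathcal C$, so its modulus is bounded below. On any time interval $I$ of length $T_1$, Plancherel's theorem gives

$$\|\hat\rho\|_{L^2(I\times\mathcal C)}\le C\|\hat\varrho\|_{L^2(I\times\mathcal C)}.$$

Split the free-transport term in $\varrho$ at $|v|=K$. The part $|v|\le K$ is $O(K)$ in $L^2(\mathbb R_t\times\mathcal C)$, by Plancherel's theorem in $t$ as in Lemma 10. The part $|v|>K$ is $O(K^{-3/2})$ in $L^2(\mathcal C)$ at each time, by (2.3). For the nonlinear term we use (5.1) and the Hausdorff–Young inequality. Altogether,

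$$\frac1{T_1}\int_I\int_{\mathcal C}|\hat E|^2\,dk\,dt\le C\Big(\frac{K^2}{T_1}+K^{-3}\Big)+CT_1^2\Big(\int_Ie(t)\,dt\Big)^2.$$

The function $e$ is bounded and tends to zero in time average, by Section 7.2. So the last term disappears when we average over consecutive intervals $I$. Let $T_1\to\infty$, then $K\to\infty$, and finally $k_1\to\infty$. This proves part 3 and completes the proof of Theorem 2. ∎

## References

1. J. Bedrossian, N. Masmoudi, C. Mouhot, *Landau damping in finite regularity for unconfined systems with screened interactions*, Comm. Pure Appl. Math. 71 (2018).
2. J. Bedrossian, N. Masmoudi, C. Mouhot, *Linearized wave-damping structure of Vlasov–Poisson in $\mathbb R^3$*, SIAM J. Math. Anal. 54 (2022).
3. G. Crippa, C. De Lellis, *Estimates and regularity results for the DiPerna–Lions flow*, J. Reine Angew. Math. 616 (2008).
4. R. DiPerna, P.-L. Lions, *Ordinary differential equations, transport theory and Sobolev spaces*, Invent. Math. 98 (1989).
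5. V. Enss, R. Weder, *The geometrical approach to multidimensional inverse scattering*, J. Math. Phys. 36 (1995).
6. R. Glassey, J. Schaeffer, *On time decay rates in Landau damping*, Comm. Partial Differential Equations 20 (1995).
7. D. Han-Kwan, T. T. Nguyen, F. Rousset, *Asymptotic stability of equilibria for screened Vlasov–Poisson systems via pointwise dispersive estimates*, Ann. PDE 7 (2021).
8. D. Han-Kwan, T. T. Nguyen, F. Rousset, *On the linearized Vlasov–Poisson system on the whole space around stable homogeneous equilibria*, Comm. Math. Phys. 387 (2021).
9. D. Holm, J. Marsden, T. Ratiu, A. Weinstein, *Nonlinear stability of fluid and plasma equilibria*, Phys. Rep. 123 (1985).
10. L. Huang, Q.-H. Nguyen, Y. Xu, *Sharp estimates for screened Vlasov–Poisson system around Penrose-stable equilibria in $\mathbb R^d$, $d\ge3$*, arXiv:2205.10261.
11. A. Ionescu, Q.-H. Nguyen, *Nonlinear Landau damping for the unconfined Vlasov–Poisson system in 2D*, arXiv:2609.28251.
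12. A. Ionescu, B. Pausader, X. Wang, K. Widmayer, *Nonlinear Landau damping for the Vlasov–Poisson system in $\mathbb R^3$: the Poisson equilibrium*, Ann. PDE 10 (2024).
13. Z. Lin, C. Zeng, *Small BGK waves and nonlinear Landau damping*, Comm. Math. Phys. 306 (2011).
14. C. Mouhot, C. Villani, *On Landau damping*, Acta Math. 207 (2011).
15. Q.-H. Nguyen, D. Wei, Z. Zhang, *A new proof of nonlinear Landau damping for the 3D Vlasov–Poisson system near Poisson equilibrium*, Acta Math. Sci. (2025).
16. T. T. Nguyen, *Landau damping and survival threshold*, arXiv:2305.08672.
17. T. T. Nguyen, *Landau damping below survival threshold*, arXiv:2412.18620.
18. R. Novikov, *Small angle scattering and X-ray transform in classical mechanics*, Ark. Mat. 37 (1999).
19. O. Penrose, *Electrostatic instabilities of a uniform non-Maxwellian plasma*, Phys. Fluids 3 (1960).
20. D. Serre, *Divergence-free positive symmetric tensors and fluid dynamics*, Ann. Inst. H. Poincaré Anal. Non Linéaire 35 (2018); and *Compensated integrability. Applications to the Vlasov–Poisson equation and other models of mathematical physics*, J. Math. Pures Appl. 127 (2019).
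21. Y. Wang, M. Xiao, H. Xiong, *Nonlinear Landau damping for the two-species screened Vlasov–Poisson system with large initial distributions*, arXiv:2603.16767.
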